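\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\att}{(\cdot,t)}

\title[The affine shape of figure eights and $n$-loops]{The Affine Shape of Figure Eights and $n$-Loops under Curve Shortening Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that under Curve Shortening flow every figure eight with lobes of equal area converges to a bow-tie when its bounding box is stretched to a square. No symmetry or convexity is assumed. The axes of the box can be kept fixed, and its sides obey a universal $\log\log$ law. This answers a question of Angenent, Sesum and Sun.

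We also show that vanishing $n$-loops converge to squeezed bow-ties, as conjectured by Angenent et al.
\end{abstract}
\maketitle

\section{Introduction}
\subsection*{Background}
We study closed immersed plane curves moving by Curve Shortening flow (CSF),
\begin{equation}
\gamma_t=\gamma_{ss},
\end{equation}
where $s$ is arc-length. An embedded curve shrinks to a round point \cite{GH,Gr87}. The simplest curves for which this fails are figure eights. Grayson \cite{Gr89} showed that the isoperimetric ratio of a figure eight blows up when its lobes have equal area, and conjectured that such a curve nevertheless shrinks to a point. Angenent, Sesum and Sun \cite{ASS} have just proved this conjecture. They ask in \cite[\S1.1]{ASS} whether the asymptotic affine shape of every such curve can be determined.

We determine this shape, together with its size. The method also applies to chains of $n$ loops.

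\subsection*{Notation}
We translate time so that the flow becomes singular at $t=0$, and write
$$\delta=-t,\qquad \tau=-\log\delta,\qquad \xi=x/\sqrt\delta .$$
Points of the plane are $X=(x,y)$, and $B_R$ is the disc of radius $R$ about the origin. We write $f\sim g$ if $f/g\to1$.

\begin{defi}
A \emph{figure eight} is a smooth closed immersed curve with turning number zero and exactly one self-intersection. It is \emph{balanced} if its two lobes have the same area.
\end{defi}

\begin{defi}
An \emph{$n$-loop} is a smooth closed immersed curve $\gamma$ of turning number $0$ or $\pm1$ such that $\gamma(-u)$ is the mirror image of $\gamma(u)$ in the $x$-axis, and whose self-intersections are exactly $n-1$ pairs of the form $\{u,-u\}$. A \emph{vanishing $n$-loop} is a CSF which consists of $n$-loops and shrinks to a point.
\end{defi}

The model $n$-loop is a curve $y=\pm f(x)$, where $f$ has $n-1$ interior zeros. A $2$-loop is a symmetric figure eight. For $n\ge2$ let
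$$\mathcal B_n=\{(x,y):|x|\le1,\ y=\pm x^{n-1}\}\cup\{(\pm1,y):|y|\le1\}.$$
The set $\mathcal B_2$ is the \emph{bow-tie}, and the others are \emph{squeezed bow-ties}.

\subsection*{Statement of the main results}
\begin{thm}\label{main}
Let $\gamma$ be a CSF which becomes singular at $t=0$.
\begin{enumerate}[label=(\alph*)]
\item Suppose that the initial curve is a balanced figure eight, and put
$$\ell(t)=2\sqrt{\delta\log\log(1/\delta)}.$$
After one fixed rigid motion of the plane, the image of $\gamma\att$ under
$$(x,y)\mapsto\Big(\frac{x}{\ell},\ \frac{\ell\,y}{\pi\delta}\Big)$$
converges to $\mathcal B_2$ in Hausdorff distance as $t\to0$.
\item Suppose that $\gamma$ is a vanishing $n$-loop, $n\ge3$, shrinking to the origin. There is $c>0$ such that, with $\ell(t)=c\,\delta^{1/n}$, the image of $\gamma\att$ under
$$(x,y)\mapsto\Big(\frac{x}{\ell},\ \frac{2\ell\,y}{n\pi\delta}\Big)$$
converges to $\mathcal B_n$ in Hausdorff distance as $t\to0$.
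\end{enumerate}
\end{thm}

\subsubsection*{Proof strategy}
We start from the method of Sun \cite{Sun24} for space curves with convex projections. The Sturmian theorem, applied to a height function, cuts the curve into graphical branches. A barrier depending only on that height and on time then bounds the gradient of each branch up to the singular time, with no information on the curvature.

Sun uses this to keep the curve from collapsing. Our curves do collapse, but barriers of this kind remain valid at the tips, where the curvature is uncontrolled. They carry information from the region $|X|\lesssim\sqrt\delta$, where the branches look like heat polynomials, to the whole curve. The position of the tips is then read off from an area identity.

We use two results from the preprint \cite{ASS}: that balanced figure eights shrink to points, and Proposition \ref{ASSprop} below.

\subsection*{Previous results}
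The bow-tie was found by Coiculescu and Schwartz \cite{CS}. They proved convergence to it for a class of figure eights with two reflection symmetries and additional hypotheses on the curvature. Part (a) removes these hypotheses and gives the size of the box.

The $n$-loops were introduced by Angenent et al.\ \cite{Shapes}. They conjectured convergence to $\mathcal B_n$ on the basis of formal asymptotics and of simulations for $n=3,4$. Part (b) proves this convergence.

A $\log\log$ law for CSF was discovered by Angenent and Vel\'azquez \cite{AV}, for the cusps of certain symmetric locally convex curves. Our constant agrees with theirs. Tangent flows that are lines with multiplicity were studied in \cite{CSSZ} for embedded ancient flows, and in \cite{Sun25} for curves with convex projections.

\subsection*{An application}
Part (a) gives the exact rate in Grayson's theorem \cite{Gr89}.

\begin{cor}
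For a balanced figure eight, the length $L$ and the total area $\mathcal A$ of the lobes satisfy
$$L\sim8\sqrt{\delta\log\log(1/\delta)},\qquad \frac{L^2}{\mathcal A}\sim\frac{32}{\pi}\log\log(1/\delta).$$
\end{cor}
\begin{proof}
We will see that the curve eventually consists of two graphs over the $x$-axis. So $\int|x_s|\,ds\sim4\ell$ and $\mathcal A\sim2\pi\delta$. By the Sturmian theorem $y$ has boundedly many critical points, so $\int|y_s|\,ds=O(\delta/\ell)=o(\ell)$.
\end{proof}

\subsection*{Outline of the paper}
\S2 collects known facts. \S3 constructs the branches and bounds their gradients. \S4 passes from the asymptotics near the origin to the shape of the whole curve. \S5 and \S6 find these asymptotics and prove Theorem \ref{main}(b). \S7 proves Theorem \ref{main}(a).

\section{Some facts about Curve Shortening flow}
From now on $\gamma$ is as in part (a) or (b) of Theorem \ref{main}. In case (a) it shrinks to a point by \cite[Corollary 1.7]{ASS}. We take this point to be the origin.

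\subsection*{The Sturmian theorem}
Let $f\not\equiv0$ solve $f_t=f_{ss}+cf$ along the flow, with $c$ smooth. By \cite{An88}, the number of its zeros is finite after the initial time, does not increase, and drops whenever there is a multiple zero. The same holds on a moving arc at whose endpoints $f\neq0$.

Similarly, the number of self-intersections does not increase, and for $t$ close to $0$ it is constant and all self-intersections are transverse (\cite{An91}, \cite[Lemma 2.3]{ASS}). A curve of turning number zero is never embedded, so a figure eight remains one.

\subsection*{Barriers}
The coordinates $x,y$ and the tangent angle $\theta$ solve $f_t=f_{ss}$. Hence a function $\varphi(x,t)$, restricted to the flow, satisfies
\begin{equation}\label{chain}
(\partial_t-\partial_s^2)\big[\varphi(x,t)\big]=\varphi_t-x_s^2\,\varphi_{xx}.
\end{equation}
Call $\varphi$ a \emph{convex barrier} if $\varphi_t=\varphi_{xx}\ge0$. By \eqref{chain}, convex barriers are supersolutions. The barrier of \cite[\S7]{Sun24}, which goes back to \cite{Gr89b}, is
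\begin{equation}\label{sine}
e^{-\lambda(t-t_1)}\cos\frac{\pi(x-x_0)}{2M},\qquad \lambda=\frac{\pi^2}{4M^2}.
\end{equation}
It is a subsolution on $|x-x_0|\le M$.

The functions $|X-X_0|^2+2t$ also solve $f_t=f_{ss}$. So for $t'<t$,
\begin{equation}\label{near}
\gamma\att\text{ lies within distance }\sqrt{2(t-t')}\text{ of }\gamma(\cdot,t').
\end{equation}

\subsection*{Graphs}
A graph $y(x,t)$ moves by CSF if $y_t=\phi_x$, where $\phi=\arctan y_x$. The difference $w=y_1-y_2$ of two solutions satisfies
\begin{equation}\label{diff}
w_t=(\alpha w_x)_x,\qquad \alpha w_x=\phi_1-\phi_2,\qquad \alpha=\int_0^1\frac{d\sigma}{1+(y_{2x}+\sigma w_x)^2}\in(0,1].
\end{equation}
We use the standard interior estimates; see \cite{LSU}, and \cite{Fr} for analyticity.

\begin{lem}\label{interior}
There are universal constants $C_j,C,\kappa>0$ with the following property. Let $y$ be a graphical solution on $Q=[x_0-\rho,x_0+\rho]\times[t_0-\rho^2,t_0]$ with $|y_x|\le1$. Then for every affine function $l(x)$,
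$$|\partial_x^j(y-l)(x_0,t_0)|\le C_j\rho^{-j}\sup_Q|y-l|.$$
Moreover $y(\cdot,t_0)-y(x_0,t_0)$ extends holomorphically to $|x-x_0|<8\kappa\rho$, where it is bounded by $C\rho$.
\end{lem}

Fix $\chi\in C_c^\infty(-1,1)$ with $\int\chi^2=1$. The next statement is \cite[Proposition 3.2]{ASS}, in the normalized form proved in \cite[\S5]{ASS}.

\begin{prop}\label{ASSprop}
Let $w$ and $\alpha>0$ be smooth on $(-4,4)\times[t_1,t_2]$, with $w_t=(\alpha w_x)_x$. Suppose that each $w\att$ has at most $D$ zeros, all simple, and extends holomorphically to $|x|<4$ with $|w|\le1$. Then
$$\mathcal L(t)=\int\chi^2\log\frac1{|w(x,t)|}\,dx$$
satisfies $\mathcal L'\le C(1+\mathcal L)$, where $C$ depends only on $D$, $\chi$ and $\sup_t\|\alpha\att\|_{C^2[-1,1]}$.
\end{prop}

\section{Sheets and branches}
\subsection*{The sheets}
The first step of the next proof is a well known blow-up argument; see \cite[\S2]{Sun25} and the references there.

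\begin{lem}\label{sheets}
There is an integer $m\ge1$ such that, for every $R$ and all $t$ close to $0$, the curve $\delta^{-1/2}\gamma\att$ meets $B_R$ in exactly $m$ arcs. As $t\to0$, each arc is $o(1)$-close in $C^1$ to a diameter.
\end{lem}
\begin{proof}
Let $\Gamma_\tau=\delta^{-1/2}\gamma\att$. By Huisken's monotonicity formula \cite{Hu}, the length of $\Gamma_\tau$ in any disc is at most a constant times the radius, the integral $(4\pi)^{-1/2}\int_{\Gamma_\tau}e^{-|X|^2/4}$ has a limit $m$, and
$$J(\tau)=\int_{\Gamma_\tau}\big|\vec k+\tfrac12X^\perp\big|^2e^{-|X|^2/4}$$
is integrable. So there is a sequence of \emph{good} times $\tau\to\infty$, with gaps tending to zero, along which $J\to0$.

At good times, parametrize $\Gamma_\tau$ by arc-length from any point of $B_R$. The curvature is locally bounded in $L^2$, so a subsequence converges in $C^1_{loc}$ to a complete solution of $\vec k=-\frac12X^\perp$. On such a solution $ke^{-|X|^2/4}$ is constant. Thus it is a line through the origin, or it is bounded and has nowhere vanishing curvature. In the second case the length bound shows that the whole closed curves converge in $C^1$. The limit then has turning number $\pm1$, so it is embedded, and so is $\Gamma_\tau$. This is false. Hence all limits are lines, and the lemma holds along good times, the number of arcs being $m$. Letting $t\to0$ in \eqref{near} shows $m\ge1$.

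Let $t'<t''$ be consecutive good times and put
\begin{equation}\label{fR}
f_R=\frac{|X|^2+2(t-t')}{R^2|t'|}.
\end{equation}
The function $f_R-1$ has $2m$ simple zeros at $t'$ and at $t''$, hence at all times in between. So $\{f_R\le1\}$ consists of $m$ continuously moving arcs. By \eqref{near}, their endpoints move by $o(\sqrt\delta)$. At an endpoint the curve stays transverse to the circle $f_R=1$, so $|\theta-\theta_0|\le\pi$ there, where $\theta_0$ is the direction of the arc at time $t'$. The maximum principle gives $|\theta-\theta_0|\le o(1)+\pi f_R$ on the arc.

Now fix $R_0$. The set $\{f_{R_0}\le1\}$ consists of $m$ arcs with almost antipodal endpoints. Taking $R\gg R_0$ shows that the oscillation of $\theta$ on each of them tends to zero.
\end{proof}

We call these arcs the \emph{sheets}. They depend continuously on $t$, and we number them in their cyclic order on the curve.

\begin{lem}\label{line}
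The number $m$ is even, and all rescaled sheets converge to one line $\Lambda$. Uniformly for $X\in\gamma\att$,
\begin{equation}\label{cone}
\operatorname{dist}(X,\Lambda)=o(|X|+\sqrt\delta).
\end{equation}
\end{lem}
\begin{proof}
Fix a large $R$, let $t'$ be close to $0$, and consider \eqref{fR} for all $t\in[t',0)$. Take the arc joining the midpoints of two consecutive sheets in $B_{\sqrt\delta}$. At its endpoints $f_R<1$. On it, $f_R-1$ has two zeros at time $t'$ and none for $t$ near $0$, so these two zeros merge. By \eqref{near}, their polar angles stay in a fixed union of $2m$ intervals of length $4/R$. Hence their initial polar angles differ by at most $16m/R$. As $R$ is arbitrary, consecutive sheets have asymptotically opposite tangents. In particular $m$ is even.

For an $n$-loop, symmetry and continuity force the common direction to converge to the horizontal or to the vertical.

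For a figure eight, $\theta$ is single valued and bounded, and $\max\theta$ decreases to a limit $\theta^*$. Let $\vartheta(t')$ be the largest value of $\theta$ at the midpoints of the sheets. The inequality $\theta\le\vartheta(t')+o(1)+Cf_R$ holds on the whole curve at time $t'$, and hence later. Letting $t\to0$ gives $\theta^*\le\vartheta(t')+o(1)+2C/R^2$. Since also $\vartheta(t')\le\max\theta(\cdot,t')$, we get $\vartheta\to\theta^*$. So the direction converges.

Finally, fix $R$. If $|X|\le R\sqrt\delta$, then \eqref{cone} is already proved. Otherwise \eqref{near} with $t'=-|X|^2/R^2$ gives $\operatorname{dist}(X,\Lambda)\le(\sqrt2/R+o(1))|X|$.
\end{proof}

We choose coordinates in which $\Lambda$ is the $x$-axis. For $n$-loops this agrees with the original coordinates:

\begin{lem}\label{looptwo}
A vanishing $n$-loop has $m=2$, and $\Lambda$ is its axis of symmetry.
\end{lem}
\begin{proof}
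We claim that two sheets cannot be disjoint in $B_{40\sqrt\delta}$ for all $t$ near $0$. Otherwise let $w>0$ be their difference, and put $\mu(\rho)=\min_{|x|\le10\rho}w(x,-\rho^2)$. Rescale $\rho$ to $1$. On $[-10,10]\times[-1,-\frac14]$ the coefficient $\alpha$ in \eqref{diff} tends to $1$ in $C^1$. Comparison with \eqref{sine}, for $M=10$, gives
$$\mu(\rho/2)\ge\big(e^{-\pi^2/400}\cos\tfrac\pi4-o(1)\big)\mu(\rho)\ge\tfrac23\mu(\rho).$$
Iterating contradicts $\mu(\rho)=o(\rho)$.

The reflection permutes the sheets of an $n$-loop, and two sheets can meet only if it exchanges them. So $m=2$ and the two sheets are exchanged. If $\Lambda$ were perpendicular to the axis of symmetry, then by \eqref{cone} the point with parameter $u=0$ would lie on a sheet. The reflection would preserve that sheet, a contradiction.
\end{proof}

\subsection*{The branches}
The function $x_s$ solves $f_t=f_{ss}+k^2f$. So for $t$ near $0$ the critical points of $x$ are nondegenerate and constant in number. We call them \emph{tips}.

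Each local maximum value of $x$ decreases strictly to $0$, so it is positive. Likewise each local minimum value is negative. Thus the arc between two consecutive tips contains exactly one zero of $x$. By \eqref{cone} there are $m$ such zeros, one on each sheet. So the curve consists of $m$ graphs
$$y=y_i(x,t),\qquad a_i(t)\le x\le b_i(t),$$
which we call \emph{branches}. The intervals $[a_i,b_i]$ shrink as $t$ increases. By Lemma \ref{sheets},
$$r(t):=\min_i\min\{-a_i(t),b_i(t)\}\quad\text{satisfies}\quad r(t)/\sqrt\delta\to\infty .$$
We put $\phi_i=\arctan y_{ix}$. When $m=2$, both branches have the same domain $[a,b]$.

\subsection*{Gradient bounds}
For $\epsilon,\rho>0$ let
$$\Omega_i^\epsilon(\rho)=\{(x,t):|x|\le\rho/\epsilon,\ -\rho^2/\epsilon\le t<0,\ a_i(t)+\epsilon\rho\le x\le b_i(t)-\epsilon\rho\}.$$

\begin{lem}\label{gradient}
For fixed $\epsilon$, the supremum of $|y_{ix}|$ over $\Omega_i^\epsilon(\rho)$ tends to $0$ as $\rho\to0$.
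\end{lem}
\begin{proof}
Fix $\eta>0$, put $t_1=-\eta\rho^2$, and let $(x_0,t_0)\in\Omega_i^\epsilon(\rho)$. If $t_0\le t_1$, use Lemmas \ref{sheets} and \ref{line}. Otherwise, the branch is defined over $|x-x_0|\le\epsilon\rho$ during $[t_1,t_0]$. There $|x_s|$ is a nonnegative supersolution, equal to $1-o(1)$ at time $t_1$. The barrier \eqref{sine} with $M=\epsilon\rho$ gives
$$|x_s|(x_0,t_0)\ge(1-o(1))e^{-\pi^2\eta/(4\epsilon^2)}.$$
Since $\eta$ is arbitrary, the lemma follows.
\end{proof}

Because the domains shrink, Lemma \ref{interior} therefore applies at every point of $\Omega_i^\epsilon(\rho)$, on a cylinder of size comparable to $\epsilon\rho$.

\subsection*{The area function}
For consecutive branches $y_i,y_j$ with difference $w=y_i-y_j$, define
\begin{equation}\label{vdef}
v(x,t)=\int_0^xw(x',t)\,dx'-\int_t^0(\phi_i-\phi_j)(0,t')\,dt'.
\end{equation}
Then $v(0,t)=o(\delta)$, and
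\begin{equation}\label{veq}
v_x=w,\qquad v_t=\phi_i-\phi_j=\alpha v_{xx}.
\end{equation}

\begin{lem}\label{area}
At a common tip of the two branches, $|v|=\pi\delta$. If $m=2$ and the curve has $d$ self-intersections, then $v\att$ has exactly $d+1$ zeros in $[a,b]$.
\end{lem}
\begin{proof}
By \eqref{veq}, $v$ is $C^1$ up to the tip. There $v_x=0$, and $v_t=-\pi$ or $\pi$ according as $v\att$ has a one-sided maximum or minimum. Since $v\to0$ as $t\to0$, the value at the tip is $\pi\delta$ or $-\pi\delta$, respectively.

Let $m=2$. The interior critical points of $v$ correspond to the self-intersections, and they are nondegenerate. By \eqref{veq}, local maximum values decrease strictly to $0$ and local minimum values increase strictly to $0$. So the $d+2$ critical values, tips included, alternate in sign.
\end{proof}

\section{From the sheets to the whole curve}
Let $H_k(x,t)$ be the polynomial solution of the heat equation with $H_k(x,0)=x^k$. The Hermite polynomial $H_k(\cdot,-1)$ has $k$ simple real zeros.

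\begin{defi}
Consider a sequence of triples $(\rho,\beta,F)$ with $\rho\to0$ and $F>0$, and put
$$Y_i^\rho(x,t)=\frac{y_i(\rho x,\rho^2t)-\beta\rho x}{F}.$$
The sequence has \emph{profile} $(Y_1,\dots,Y_m)$, where the $Y_i$ are polynomials, if
\begin{enumerate}[label=(\roman*)]
\item $Y_i^\rho\to Y_i$ locally uniformly on $\R\times(-\infty,0)$;
\item for each $R$, the $Y_i^\rho$ are uniformly bounded on the part of their domains where $|x|\le R$ and $-1\le t<0$.
\end{enumerate}
\end{defi}

\begin{lem}\label{uptotips}
Suppose that the sequence has profile $(Y_1,\dots,Y_m)$.
\begin{enumerate}[label=(\alph*)]
\item For each $\epsilon$, the function $Y_i^\rho-Y_i$ and its $x$-derivative tend to zero uniformly on the rescaled set $\Omega_i^\epsilon(\rho)$.
\item Uniformly on bounded parts of the domain, tips included,
$$\min_jY_j-o(1)\le Y_i^\rho\le\max_jY_j+o(1).$$
\end{enumerate}
\end{lem}
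\begin{proof}
The $Y_i^\rho$ are restrictions of one linear function $Y^\rho$ to the rescaled flow, so they solve $f_t=f_{ss}$. Let $x_0$ range over a bounded set and fix $\nu>0$. Consider the convex barrier
$$\max_jY_j(x_0,0)+\nu+K\big((x-x_0)^2+2(t+\eta)\big)$$
on $|x-x_0|\le\epsilon$, $t\ge-\eta$. By (i) and (ii), we can choose $K$ independent of small $\eta$ so that, for small $\rho$, the barrier exceeds $Y^\rho$ where $t=-\eta$ or $|x-x_0|=\epsilon$. The maximum principle gives
$$Y^\rho\le\max_jY_j(x_0,0)+\nu+2K\eta\qquad\text{for }x=x_0,\ -\eta\le t<0.$$
Take $\nu$ and then $\eta$ small, and use (i) for $t\le-\eta$. This is the upper bound in (b), and the lower bound is symmetric.

At a point of the rescaled $\Omega_i^\epsilon(\rho)$, the same argument applies to the $i$-th branch alone, with $Y_i$ in place of $\max_jY_j$. This gives the uniform convergence in (a). The derivatives converge by Lemma \ref{interior} and interpolation.
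\end{proof}

\begin{prop}\label{shape}
Let $m=2$ and $k\ge1$. Let $\beta(\rho)$ be a real function and $F(\rho)$ a positive nondecreasing function. Suppose that every sequence $\rho\to0$ has a subsequence along which $(\rho,\beta(\rho),F(\rho))$ has profile $\pm(H_k,-H_k)$. Then the curve has exactly $k$ self-intersections,
\begin{equation}\label{size}
-a\sim b,\qquad b\,F(b)\sim\tfrac12(k+1)\pi\delta,
\end{equation}
and the image of $\gamma\att$ under
$$(x,y)\mapsto\Big(\frac xb,\ \frac{y-\beta(b)x}{F(b)}\Big)$$
converges to $\mathcal B_{k+1}$ in Hausdorff distance.
\end{prop}
\begin{proof}
We claim that along such a subsequence
\begin{equation}\label{vlim}
\frac{v(\rho x,\rho^2t)}{\rho F(\rho)}\mp\frac{2}{k+1}H_{k+1}(x,t)\to0
\end{equation}
uniformly on bounded parts of the domain. In the first integral of \eqref{vdef}, the rescaled integrand is bounded, and it converges away from the tips by Lemma \ref{uptotips}. For the second integral, the hypothesis at scale $\sqrt\delta$ gives $|\phi_1-\phi_2|(0,t)\le CF(\sqrt\delta)/\sqrt\delta$. So the times $t'>-\eta\rho^2$ contribute at most $C\sqrt\eta\,\rho F(\rho)$, while for earlier times the rescaled integrand converges. The limit $V$ satisfies $V_x=\pm2H_k$, $V_t=V_{xx}$ and $V(0,0)=0$. This proves \eqref{vlim}.

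Apply \eqref{vlim} at a zero $(x,t)$ of $v$, with $\rho=|x|+\sqrt\delta$. Since $H_{k+1}(\pm1,0)\ne0$, we get $|x|\le C\sqrt\delta$. In this region \eqref{vlim} holds in $C^1$ with $\rho=\sqrt\delta$. So $v\att$ has $k+1$ zeros, and there are $k$ self-intersections by Lemma \ref{area}.

Next apply \eqref{vlim} at the right tip, with $\rho=b(t)$. The rescaled time $t/b^2$ tends to $0$, so Lemma \ref{area} gives the second relation in \eqref{size}. It also holds with $-a$ in place of $b$. As $F$ is nondecreasing, $-a\sim b$.

Finally, apply Lemma \ref{uptotips} with $\rho=b(t)$. Over $|x|\le1-\epsilon$, the rescaled branches converge to $y=\pm x^k$. Each of the two remaining arcs joins these branches inside the set where $1-\epsilon\le|x|\le1+o(1)$ and $|y|\le1+o(1)$. Letting $\epsilon\to0$, we see that these arcs converge to the vertical sides of $\mathcal B_{k+1}$.
\end{proof}

\section{The excess}
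Define
$$E(\rho)=\min_{\beta\in\R}\ \sup\{|y-\beta x|:(x,y)\in\gamma\att,\ |x|\le\rho,\ -\rho^2\le t<0\},$$
and let $\beta(\rho)$ be a minimizer. The function $E$ is positive and nondecreasing. By \eqref{cone}, $E(\rho)=o(\rho)$ and $\beta(\rho)\to0$. Evaluating at $x=\rho$, $t=-\rho^2$ gives
\begin{equation}\label{tilt}
|\beta(\sigma)-\beta(\rho)|\le4E(\sigma)/\sigma\qquad(\rho\le\sigma\le2\rho).
\end{equation}
We call the flow \emph{fast} if $E(\rho)=O(\rho^{3/2})$, and \emph{slow} otherwise. The slow case is handled by a three-annulus argument in the spirit of \cite{Si}.

\begin{prop}\label{slow}
Let the flow be slow. Then every sequence $\rho\to0$ has a subsequence along which $(\rho,\beta(\rho),E(\rho))$ has a profile $(c_1x,\dots,c_mx)$, with $\max c_i=1$ and $\min c_i=-1$.
\end{prop}
\begin{proof}
Fix a small $\rho_0$ and put $G(\rho)=E(\rho)\rho^{-3/2}$. Call $\rho$ \emph{admissible} if $G\le2G(\rho)$ on $[\rho,\rho_0]$. Since $G$ is unbounded, there are arbitrarily small admissible scales.

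Take a sequence of admissible scales tending to $0$. Summing \eqref{tilt} dyadically gives
$$|Y_i^\rho|\le C(1+|x|+\sqrt{-t})^{3/2}\qquad\text{for }|x|,\sqrt{-t}\le\rho_0/\rho.$$
By Lemma \ref{interior}, a subsequence converges on $t<0$ to ancient solutions of the heat equation with the same growth. These are affine functions of $x$. So the subsequence has a profile $Y_i=p_i+c_ix$.

By Lemma \ref{uptotips}(b), the ratio $E(\lambda\rho)/E(\rho)$ converges, locally uniformly in $\lambda>0$, to
$$e(\lambda)=\min_\beta\max_i\big(|p_i|+\lambda|c_i-\beta|\big).$$
Put $\bar p=\max|p_i|$ and $\bar c=\frac12(\max c_i-\min c_i)$. Then $e(1)=1$, the quotient $e(\lambda)/\lambda$ is nonincreasing, and
\begin{equation}\label{ebounds}
\max\{\bar p,\bar c\lambda\}\le e(\lambda)\le\bar p+\bar c\lambda.
\end{equation}
In particular $e(\lambda)\lambda^{-3/2}$ is decreasing, and is at least $\sqrt2$ for $\lambda\le\frac12$. So if $\rho$ is admissible and small enough, every scale in $[\rho/4,\rho/2]$ is admissible. By induction, all small scales are admissible.

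It remains to show that $\bar p=0$. Consider the property
\begin{equation}\label{star}
E(\rho/100)\ge E(\rho)/10.
\end{equation}
If it holds along a sequence, then \eqref{ebounds} gives $\bar p+\bar c/100\ge\bar c/10$, and so $e(10^{-4})\ge\bar p\ge\frac9{10}e(10^{-2})$. Hence, for small $\rho$, property \eqref{star} passes from $\rho$ to $\rho/100$. Iterating would contradict $E(\rho)=o(\rho)$. So \eqref{star} fails at all small scales.

It follows that $e(\lambda/100)\le e(\lambda)/10$ for all $\lambda$. Thus $\bar p=0$ and $\bar c=1$. The normalization gives $\max|c_i|\le1$, which finishes the proof.
\end{proof}

\section{The fast case and the proof of Theorem \ref{main}(b)}
Until the end of Lemma \ref{finite}, assume that the flow is fast. By \eqref{tilt}, $\beta(\rho)=O(\rho^{1/2})$. So on the whole curve
\begin{equation}\label{flat}
|y|\le C(|x|+\sqrt\delta)^{3/2}.
\end{equation}
Lemma \ref{area} now gives $r(t)\ge c\,\delta^{2/5}$. Applying Lemmas \ref{gradient} and \ref{interior} at this scale,
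\begin{equation}\label{derivs}
|\partial_x^jy_i|\le C_j\,\delta^{\frac25(\frac32-j)}\qquad\text{for }|x|\le\tfrac c2\,\delta^{2/5}.
\end{equation}

\subsection*{Expansion in heat polynomials}
Let $w$ be the difference of two consecutive branches. Choose $\zeta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. In this section put
$$R=\delta^{-1/20},\qquad z(\xi,\tau)=\zeta(\xi/R)\,w(\sqrt\delta\,\xi,t).$$
Let $\|\cdot\|$ be the norm of $L^2(e^{-\xi^2/4}d\xi)$. The operator $L=\partial_\xi^2-\frac\xi2\partial_\xi$ is self-adjoint on this space, with eigenfunctions $H_k(\cdot,-1)$ and eigenvalues $-k/2$. Put $\|z\|_j=\|(1-L)^{j/2}z\|$. We use the standard inequalities
\begin{equation}\label{gauss}
\|z_\xi\|+\|\xi z\|\le C\|z\|_1,\qquad\|z_{\xi\xi}\|\le\|z\|_2,\qquad|z(\xi)|\le C\|z\|_1e^{\xi^2/8}.
\end{equation}

By \eqref{derivs}, each $\|z\|_j$ is bounded, and $|\alpha-1|+|\alpha_\xi|\le C\delta^{2/5}$ for $|\xi|\le2R$. By \eqref{diff}, we have $z_\tau=Lz+f$. Here $f$ is the sum of $((\alpha-1)z_\xi)_\xi$ and a bounded function supported in $R\le|\xi|\le2R$. Thus
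\begin{equation}\label{error}
\begin{aligned}
\|f\|&\le C\delta^{2/5}\|z\|_2+Ce^{-R^2/8},\\
|\langle f,z\rangle|&\le C\delta^{2/5}\|z\|_1^2+Ce^{-R^2/8}\|z\|,
\end{aligned}
\end{equation}
where the second line uses an integration by parts.

We say that $w$ has \emph{infinite order} if $\|z\|=O(\delta^N)$ for every $N$. By interpolation, the same then holds for every $\|z\|_j$.

\begin{lem}\label{expansion}
If $w$ does not have infinite order, there are $k\ge2$ and $c_k\ne0$ such that $\delta^{-k/2}z\to c_kH_k(\cdot,-1)$ in every norm $\|\cdot\|_j$.
\end{lem}
\begin{proof}
Let $\lambda<\infty$ be the supremum of the exponents $\lambda'$ with $\|z\|=O(\delta^{\lambda'})$. By interpolation, $\|z\|_2=O(\delta^{\lambda-\epsilon})$ for every $\epsilon>0$. Choose $\mu\in(\lambda,\lambda+\frac25)$ with $2\mu\notin\mathbb Z$. Then $\|f\|=O(\delta^\mu)$, and Duhamel's formula gives
$$z=\sum_{k<2\mu}c_k\,\delta^{k/2}H_k(\cdot,-1)+O(\delta^\mu)$$
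in the norm $\|\cdot\|$. Since $\mu>\lambda$, some $c_k$ is nonzero. Take the first one, and apply interpolation to the remainder. Finally, \eqref{flat} forces $k\ge2$.
\end{proof}

To reach the tips we use the convex barrier
$$\Psi_\rho(x,t)=\Big(2-\frac{4t}{\rho^2}\Big)^{-1/2}\exp\frac{x^2}{2\rho^2-4t},\qquad-\rho^2\le t\le0.$$
If $\|z\|_1=O(\delta^{N/2})$, then on the whole domain of $w$
\begin{equation}\label{initial}
|w(x,-\rho^2)|\le C\rho^Ne^{x^2/(8\rho^2)}.
\end{equation}
For $|\xi|\le R$ this follows from \eqref{gauss}. For $|\xi|\ge R$ the right side tends to infinity as $\rho\to0$.

\subsection*{Infinite order does not occur}
\begin{lem}\label{finite}
For some pair of consecutive branches, $w$ does not have infinite order.
\end{lem}
\begin{proof}
Suppose that all these differences have infinite order.

\emph{Step 1: the tips are very far away.} Take two branches with a common right tip $x=b(t)$, and fix $N$. Then $v(0,t)=O(\delta^N)$. Together with \eqref{initial}, this gives
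$$|v|\le C_N\rho^N\Psi_\rho$$
on $\{t=-\rho^2,\ x\ge0\}$ and on $\{x=0,\ t\ge-\rho^2\}$. At the tip $v_x=0<\partial_x\Psi_\rho$, so $\pm v-C_N\rho^N\Psi_\rho$ has no maximum there. By \eqref{veq} and the maximum principle, the inequality holds for all $x\in[0,b(t)]$ and $t\ge-\rho^2$.

Taking $\rho=x=b(t)$ gives $\pi\delta\le C_Nb^N$. Left tips are treated in the same way. So for each $\epsilon>0$ we have $r(t)\ge\delta^\epsilon$ when $t$ is near $0$.

\emph{Step 2: a weak lower bound.} Let $g$ be holomorphic on $|x|<4$ with $|g|\le1$. For $0<\sigma\le1$ put $\Lambda_\sigma=-\log\sup_{[-\sigma,\sigma]}|g|$. Then
\begin{equation}\label{complex}
\Lambda_1\le\int\chi^2\log\frac1{|g|}\le C\Lambda_1,\qquad\Lambda_\sigma\le C\Lambda_1\log\frac2\sigma.
\end{equation}
The upper bound for the integral follows from the Riesz representation of $\log|g|$. The last inequality is the two-constants theorem in the disc slit along $[-\sigma,\sigma]$.

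Fix one difference $w$ and an integer $N\ge3$. Put $\rho_j=2^{-j}$ and $t_j=-\rho_j^N$. For large $j$ and $t\in[t_j,t_{j+1}]$, Step 1 gives $r(t)\ge\rho_j$. By Lemmas \ref{gradient} and \ref{interior}, $w(\kappa\rho_jx,t)$ is then holomorphic on $|x|<4$ and bounded by $\frac12$. Its real zeros are simple and bounded in number, and the rescaled coefficient $\alpha$ is bounded in $C^2$. Let
$$\mathcal L_j(t)=\int\chi^2(x)\log\frac1{|w(\kappa\rho_jx,t)|}\,dx\ \ge\log2 .$$
Since $t_{j+1}-t_j\le(\kappa\rho_j)^2$, Proposition \ref{ASSprop} gives $\mathcal L_j(t)\le C\mathcal L_j(t_j)$ on $[t_j,t_{j+1}]$. By \eqref{complex}, $\mathcal L_{j+1}(t_{j+1})\le C\mathcal L_j(t_{j+1})$. Hence $\mathcal L_j\le C_NC_0^j$, with $C_0$ independent of $N$. Using \eqref{complex} once more,
$$-\log\sup_{|x|\le\sqrt\delta}|w(x,t)|\le C_N\,\delta^{-(\log_2C_0)/N}\log\frac1\delta .$$
Take $N$ large. As $z_\xi$ is bounded, we conclude that for large $\tau$
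\begin{equation}\label{weak}
\|z\|\ge\exp(-\delta^{-1/20}).
\end{equation}

\emph{Step 3: a polynomial lower bound.} We use the frequency argument of Agmon and Nirenberg \cite{AN}. Since $R^2=\delta^{-1/10}$, inequality \eqref{weak} lets us absorb the last term in each line of \eqref{error}. Put
$$\mathcal N=\frac{\|z\|_1^2}{\|z\|^2},\qquad\mathcal D=\frac{\|(1-L-\mathcal N)z\|}{\|z\|}.$$
Then
\begin{align*}
(\log\|z\|)'&=1-(1+o(1))\mathcal N,\\
\mathcal N'&\le-2\mathcal D^2+C\delta^{2/5}\mathcal D(\mathcal D+\mathcal N)\le C\delta^{4/5}\mathcal N^2 .
\end{align*}
By the first line and \eqref{weak}, there are arbitrarily large $\tau_1$ with $\mathcal N(\tau_1)\le e^{\tau_1/10}$. By the second line, $1/\mathcal N\ge e^{-\tau_1/10}-Ce^{-4\tau_1/5}>0$ for all $\tau\ge\tau_1$. So $\mathcal N$ is bounded, and $\|z\|\ge\delta^C$ for some $C$. This contradicts infinite order.
\end{proof}

\begin{cor}\label{eightslow}
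A balanced figure eight is slow and has $m=2$. Proposition \ref{shape} applies to it with $k=1$ and $F=E$.
\end{cor}
\begin{proof}
In the fast case, Lemmas \ref{expansion} and \ref{finite} give two sheets that cross at least twice. So a figure eight is slow. In Proposition \ref{slow}, any two sheets with $c_i\ne c_j$ cross, and there are at least $m-1$ such pairs. Hence $m=2$, and the profile is $\pm(x,-x)$.
\end{proof}

\subsection*{Proof of Theorem \ref{main}(b)}
By Lemma \ref{looptwo}, $m=2$ and $y_2=-y_1$. If the flow were slow, Propositions \ref{slow} and \ref{shape} would give $n-1=1$. So it is fast.

By Lemma \ref{finite}, Lemma \ref{expansion} applies to $w=2y_1$. By \eqref{initial}, $|y|\le C\rho^k\Psi_\rho$ on the whole curve at time $-\rho^2$, and hence at all later times. So, with $K=|c_k|/2$, the triples $(\rho,0,K\rho^k)$ have profile $\pm(H_k,-H_k)$.

Proposition \ref{shape} gives $k=n-1$ and $Kb^n\sim n\pi\delta/2$, together with the convergence to $\mathcal B_n$. This is the assertion, with $c=(n\pi/(2K))^{1/n}$.\qed

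\section{Proof of Theorem \ref{main}(a)}
Let $\gamma$ be a balanced figure eight. By Corollary \ref{eightslow}, it remains to find $b(t)$ and to remove the shear $\beta(b)$.

Call the branches $y_\pm$, with $y_+>y_-$ to the right of the crossing. Then $\phi_\pm=\mp\pi/2$ at both tips. In this section put
$$p(\tau)=\phi_+(0,t),\qquad q(\tau)=-\phi_-(0,t),\qquad A=\frac{p+q}2,\qquad R(\tau)=\frac{b}{\sqrt\delta}.$$
Every statement below about $\phi_+$ and $p$ also holds for $-\phi_-$ and $q$.

The profile is $(x,-x)$. So Lemma \ref{uptotips} gives $E(\sqrt\delta)\sim A\sqrt\delta$ and $y_\pm(0,t)=o(A\sqrt\delta)$, as well as
\begin{equation}\label{slope}
\phi_+=p(\tau)+o(A(\tau))\quad\text{on }\Omega_+^\epsilon(e^{-\tau/2}).
\end{equation}
In particular $p$, $q$ and $A$ change by $o(A)$ over bounded intervals of $\tau$. Therefore $A(\tau-\sigma)=A(\tau)e^{o(1+\sigma)}$ for $\sigma\ge0$, as $\tau-\sigma\to\infty$. Using \eqref{slope} at the scale $\max\{|x|,\sqrt\delta\}$ and summing the changes of $p$, we get
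\begin{equation}\label{slope2}
|\phi_+(x,t)-p(\tau)|\le o(A(\tau))(1+\xi^2)\qquad\text{for }|\xi|\le(1-\epsilon)R.
\end{equation}

Let $\hat\tau=\tau-2\log R$, so that $e^{-\hat\tau/2}=b$. Then \eqref{size} reads
\begin{equation}\label{AR}
A(\hat\tau)R(\tau)^2\to\pi,\qquad\text{and hence}\qquad R(\tau)=A(\tau)^{-1/2+o(1)}.
\end{equation}

\subsection*{The influence of the tips}
Let $g$ solve $g''-\frac\xi2g'=1$ with $g(0)=g'(0)=0$. Then $g'=e^{\xi^2/4}\int_0^\xi e^{-\sigma^2/4}d\sigma$. So $g$ is even and convex, and $\log g\sim\xi^2/4$ at infinity. Thus $\tau+g(\xi)$ is a convex barrier.

\begin{lem}\label{leak}
Fix $\epsilon>0$. If $0<R_0\le(1-\epsilon)R$ on $[\tau_1,\tau_2]$, then as $\tau_1\to\infty$
$$|p(\tau_2)-p(\tau_1)|\le o(A(\tau_1))+\pi\,\frac{\tau_2-\tau_1}{g(R_0)}.$$
\end{lem}
\begin{proof}
On $|\xi|\le R_0$, compare $\pm(\phi_+-p(\tau_1))$ with the convex barrier
$$o(A(\tau_1))\Big(1+\frac{x^2+2(t-t_1)}{|t_1|}\Big)+\pi\,\frac{\tau-\tau_1+g(\xi)}{g(R_0)}.$$
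It dominates at time $t_1$ by \eqref{slope2}, and it is at least $\pi$ where $|\xi|=R_0$. Evaluate at $x=0$.
\end{proof}

Apply the lemma on subintervals of $[\hat\tau,\tau]$, with $R_0=R(\tau)^{1/2}$. This is allowed by \eqref{AR}, and the last term is smaller than any power of $A$. So $p$ and $q$ change by $o(A)$ on $[\hat\tau,\tau]$. Now \eqref{slope} and \eqref{AR} improve to
\begin{equation}\label{uniform}
AR^2\to\pi,\qquad\phi_+=p+o(A)\quad\text{for }|x|\le(1-\epsilon)b,
\end{equation}
with all quantities taken at the same time.

By the maximum principle, $P(\tau)=\max\phi_+\att$ and $Q(\tau)=\max(-\phi_-\att)$ are nonincreasing.

\begin{lem}\label{PQ}
We have $P=p+o(A)$ and $Q=q+o(A)$.
\end{lem}
\begin{proof}
Fix $t$ and put $\rho=b(t)$. Consider the time $-\rho^2$, which corresponds to $\hat\tau$. For $|\xi|\le R(\hat\tau)/2$ we have \eqref{uniform}. Elsewhere
$$\phi_+-p\le\pi\big(2\xi/R(\hat\tau)\big)^4=O(A^2)\,\xi^4.$$
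So at time $t'=-\rho^2$, on the whole branch,
$$\phi_+\le p(\hat\tau)+o(A)\big(1+H_4(x/\rho,\,1+t'/\rho^2)\big).$$
The right side is a convex barrier for $t'\ge-\rho^2$, and $\phi_+=-\pi/2$ at the tips. So the inequality persists. At $t'=t$ it gives $P\le p(\hat\tau)+o(A)=p+o(A)$. Clearly $P\ge p$.
\end{proof}

Thus $P$ and $Q$ decrease to $0$, and $A$ is asymptotic to the continuous nonincreasing function $B=(P+Q)/2$. Since $P,Q\ge0$, we also have $p,q=O(A)$.

\subsection*{The size of the bow-tie}
\begin{prop}\label{loglog}
$R(\tau)^2\sim4\log\tau$.
\end{prop}
\begin{proof}
\emph{Upper bound.} Fix $\epsilon>0$. Given a large $\tau$, choose $\tau_1<\tau$ with $B(\tau_1)=(1+\epsilon)B(\tau)$. Then $\tau_1\to\infty$ with $\tau$. By \eqref{uniform}, Lemma \ref{leak} applies on $[\tau_1,\tau]$ with $R_0=(1-\epsilon)^2R(\tau)$. It gives $\frac\epsilon2A(\tau)\le\pi\tau/g(R_0)$. Taking logarithms, $(1-C\epsilon)R^2\le4\log\tau$.

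\emph{Lower bound.} Fix a small $\eta>0$, and let $\tau$ be so large that $P(\tau)\le\eta$. Rescale the flow so that $\tau$ corresponds to $t=-1$. From then on the curve lies in $|x|<R_1:=(1+\eta)R(\tau)$. For $t>-1$ let
$$\varphi=\eta\operatorname{erfc}\Big(\frac{R_1-x}{2\cos\eta\,\sqrt{t+1}}\Big),\qquad f=P(\tau)-\phi_+\ge0 .$$
On the branch, $\varphi$ is convex in $x$, is at most $\eta$, and tends to $0$ as $t\to-1$. At the tips $f\ge\pi/2>\varphi$. Wherever $f<\varphi$ we have $|\phi_+|\le\eta$, so $x_s^2\ge\cos^2\eta$ and $\varphi$ is a subsolution by \eqref{chain}. The maximum principle gives $f\ge\varphi$.

At time $t=-\eta^2$ the curve lies in $|x|\le2\eta R(\tau)$, by \eqref{uniform}. With $\sigma=2\log(1/\eta)$, we obtain for large $\tau$
$$P(\tau)-P(\tau+\sigma)\ge\exp\big(-(1+C\eta)R(\tau)^2/4\big).$$
Sum this over steps of length $\sigma$ in $[\tau/2,\tau]$. On that interval $R\le(1+o(1))R(\tau)$, because $B$ is nonincreasing. So
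$$1\ge\frac{\tau}{4\sigma}\exp\big(-(1+C\eta)R(\tau)^2/4\big).$$
Since $\epsilon$ and $\eta$ are arbitrary, the proposition follows.
\end{proof}

\subsection*{The axes of the bow-tie}
The last step compares the curve with its mirror image in a slightly tilted line, as in Alexandrov's reflection method.

\begin{prop}\label{axes}
$p-q=o(A)$.
\end{prop}
\begin{proof}
Suppose not. After reflecting in the $x$-axis if necessary, there are $\eta>0$ and times $t_1$ arbitrarily close to $0$ at which $\omega:=(p-q)/4\ge\eta A$. Below, $A$ and $b$ denote the values at $t_1$. We have $\omega=O(A)$, and $|y|=O(Ab)$ on $\gamma(\cdot,t_1)$.

Rotate the coordinate axes by the angle $\omega$. At one fixed earlier time, $x$ has exactly two critical points, both nondegenerate. For small $\omega$ the same is true of the rotated coordinate, and by the Sturmian theorem it remains true. So in the new coordinates the curve still consists of two branches over a shrinking interval. Denote these again by $y_\pm$, and put
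$$U(x,t)=\int_0^x(y_++y_-)(x',t)\,dx'-\int_t^0(\phi_++\phi_-)(0,t')\,dt'.$$
Then $U$ is $C^1$ up to the tips, and $U_t=\phi_++\phi_-$. Thus $U_t=0$ at the tips, and elsewhere $U_t$ has the sign of $U_{xx}$.

The rotation decreases all angles by $\omega$. So at time $t_1$, \eqref{uniform} gives
$$y_++y_-=2\omega x+o(A)\big(|x|+\sqrt{|t_1|}\big)\qquad\text{for }|x|\le(1-\epsilon)b.$$
On the rest of the interval, whose length is $O(\epsilon b)$, this sum is $O(Ab)$. Also $(\phi_++\phi_-)(0,t)$ equals $2\omega+o(A)$ on $[t_1,\epsilon t_1]$, and is $O(A)$ afterwards. As $\epsilon$ is arbitrary,
$$U(x,t_1)=\omega(x^2+2t_1)+o(A)(x^2+|t_1|)$$
on the whole interval. Fix $t_1$ close enough to $0$. Then $U(\cdot,t_1)$ is positive for $|x|\ge2\sqrt{|t_1|}$. By \eqref{uniform}, it is convex for $|x|\le2\sqrt{|t_1|}$. So the set where it is negative is an interval.

With $\omega$ now fixed, let $t\to0$. Both sheets converge to the line of slope $-\tan\omega$. Hence
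$$U=-x^2\tan\omega+2\omega\delta+o(\delta)\qquad\text{for }|x|\le2\sqrt\delta.$$
So at some time $t_2>t_1$, the function $U$ takes the signs $-,+,-$ at three points, in this order.

Consider the components of $\{U\ne0\}$ in the closed domain of $U$ between times $t_1$ and $t_2$. Each of them meets $t=t_1$. Otherwise, say for a positive component, $U-\nu(t-t_1)$ would have a positive maximum on it for small $\nu>0$. The intervals shrink, so $U_t\ge\nu$ at that point. This is impossible at a tip, where $U_t=0$, and elsewhere, where $U_{xx}\le0$.

So each of the three points is joined to time $t_1$ by a path on which $U$ keeps its sign. The positive path separates the two negative ones. Hence $U(\cdot,t_1)$ also takes the signs $-,+,-$ in this order, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Proposition \ref{loglog} gives $b\sim\ell$, and then \eqref{size} gives $E(b)\sim\pi\delta/\ell$. By Lemma \ref{uptotips} at scale $b$, and by Proposition \ref{axes},
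$$\beta(b)=\tfrac12\big(\tan p(\hat\tau)-\tan q(\hat\tau)\big)+o(A(\hat\tau))=o\big(E(b)/b\big).$$
So the shear in Proposition \ref{shape} is negligible, and the convergence to $\mathcal B_2$ holds in the stated normalization.
\end{proof}

\end{document}
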